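# Large Deviations for a Dilute Bose Gas through Coupled Gross–Pitaevskii Equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** In the ground state of a Bose gas in the Gross–Pitaevskii regime, averages of bounded one-particle observables obey a law of large numbers and a central limit theorem. Nam and Rademacher conjectured a corresponding large deviation bound. This paper proves the conjecture and identifies the exact rate function in a neighbourhood of the mean, for every bounded observable and every eigenfunction with excitation energy $o(N)$. The limiting cumulant generating functional is real analytic. It is given by the action of a forward-backward system of Gross–Pitaevskii equations on an infinite interval of imaginary time. The same method gives the exact rate function near the mean for the mean-field dynamics, at any time and with Coulomb interaction allowed, where previous bounds matched only to second order.

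## 1 Introduction

Lieb and Seiringer [14] proved that the ground state of a Bose gas in the Gross–Pitaevskii regime is completely condensed. This is a law of large numbers [3]: if a one-particle observable $O$ is measured on each of the $N$ particles, the average outcome converges to the expectation $m$ of $O$ in the condensate.

The Gaussian fluctuations around $m$ were obtained by Rademacher and Schlein [21], using the Bogoliubov theory of [4]. Nam and Rademacher [16] then bounded exponential moments of the number of particles outside the condensate. In [16, Remark 1.3] they conjectured that for every bounded self-adjoint $O$ there is $\sigma_0>0$ such that, for small $x>0$,
$$
\limsup_{N\to\infty}\frac1N\log\mathbb P\Big[\frac1N\sum_{j=1}^NO_j-m>x\Big]\le-\frac{x^2}{2\sigma_0^2}+\mathcal O(x^{5/2}).\tag{1.1}
$$

Bounds of this form are known in the less singular mean-field regime. They are due to Kirkpatrick, Rademacher and Schlein [11] and to Rademacher and Seiringer [22] for the dynamics, and to Rademacher [20] for the ground state with a small potential. These works require $O$ to be bounded on $H^2$. Their upper and lower bounds agree only at order $x^2$, so they leave open whether the limit exists. The later results [2, 9, 10] concern the number of particles inside or outside the condensate.

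We prove (1.1) in a sharper form: the limit exists, and it is an analytic function of $x$ determined by a nonlinear boundary value problem. We obtain the analogous statement for the mean-field dynamics.

Subsection 1.1 describes the model and the associated Hamilton–Jacobi equation. Subsection 1.2 introduces its characteristics and explains the method. The results are stated in Subsection 2.1, and remaining questions are collected in Subsection 2.2.

### 1.1 A Hamilton–Jacobi Equation for the Bose Gas

Let $\mathbb T=\mathbb R^3/\mathbb Z^3$. For a function $g$ on $\mathbb R^3$, set $g_N(x)=\sum_{n\in\mathbb Z^3}g(N(x+n))$. The Hamiltonian is
$$
H_N=\sum_{j=1}^N-\Delta_j+\sum_{i<j}N^2V_N(x_i-x_j),\tag{1.2}
$$
acting on symmetric functions in $H^2(\mathbb T^N)$. We assume
$$
V\in L^2(\mathbb R^3)\text{ is nonnegative, radial, compactly supported and nonzero.}\tag{H1}
$$
The scattering solution $\omega\in\dot H^1(\mathbb R^3)$ and the scattering length $\mathfrak a$ are defined by
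$$
(-2\Delta+V)\omega=V,\qquad b:=8\pi\mathfrak a=\int V(1-\omega).\tag{1.3}
$$
One has $0\le\omega\le1$. Scalar products are antilinear on the left, and $\|\cdot\|$ denotes the $L^2$ norm or the corresponding operator norm. A subscript on an operator indicates the particles on which it acts.

A normalized symmetric $\Psi_N$ gives a probability law $\mathbb P$ to $\sum_jO_j$ through the spectral theorem. For a bounded, positive and invertible one-particle operator $M$, define
$$
\Lambda_N(M):=\frac1N\log\langle\Psi_N,M^{\otimes N}\Psi_N\rangle.\tag{1.4}
$$
The cumulant generating functional is $\Lambda_N(e^O)$. The functional $\Lambda_N$ is increasing in $M$, and $\Lambda_N(cM)=\log c+\Lambda_N(M)$. Hence the family $(\Lambda_N)$ is locally bounded and equicontinuous in operator norm.

Suppose, as a motivation only, that $\int\eta^{\otimes N}\Psi_N\approx e^{NS}$ for complex functions $\eta$. Test the eigenvalue equation against $\eta^{\otimes N}$, and replace the potential by a contact interaction of strength $b$. At energy $Nb/2$ this gives the functional Hamilton–Jacobi equation
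$$
\mathcal E\Big(\eta,\frac{\partial S}{\partial\eta}\Big)=0,\qquad \mathcal E(\eta,\psi):=\int\nabla\eta\cdot\nabla\psi+\frac b2\int(\eta^2\psi^2-1).\tag{1.5}
$$

### 1.2 Coupled Gross–Pitaevskii Equations as Characteristics

The characteristics of (1.5) that start from the condensate solve, for $s\in(-\infty,0)$,
$$
\partial_s\psi=\Delta\psi-U\psi,\qquad \partial_s\eta=-\Delta\eta+U\eta,\qquad U:=b\,\eta\psi-b\int\eta^2\psi,\tag{1.6}
$$
together with
$$
\int\eta=\int\eta\psi=1,\qquad(\eta,\psi)\to(1,1)\quad\text{as }s\to-\infty.\tag{1.7}
$$
The equation for $\psi$ is dissipative forwards in time, and the equation for $\eta$ is dissipative backwards. The observable enters only through the terminal condition
$$
\eta=\frac{\overline{e^O\psi}}{\langle\psi,e^O\psi\rangle},\tag{1.8}
$$
imposed at $s=0$. The action of a solution with $\eta(0)=1+\zeta$ is
$$
S(\zeta):=\int_{-\infty}^0\ell(s)\,ds,\qquad \ell:=\frac b2\int(\eta^2\psi^2-2\eta^2\psi+1).\tag{1.9}
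$$

This strategy comes from Qi [19], who builds on the Hamilton–Jacobi equation for hard spheres in [5]. There, a candidate for the limiting cumulant generating functional is constructed for all times from a symmetric forward-backward pair. Each component is integrated in its dissipative direction, and a contraction closes in time-weighted norms. Sections 3 and 4 apply this idea to (1.6). Complex trajectories with conditions at both ends also have a long formal history in coherent state path integrals [12].

The main task is then to show that the action is the limit of the many-body functional. From the pair $(\eta,\psi)$ we build a path of positive operators $M_s$, and we estimate $\frac d{ds}\Lambda_N(M_s)$. Weighted estimates of this kind go back to Agmon [1], and related ones appear in [11, 16]. Letting the weight follow the nonlinear characteristics removes the errors of order $N\|O\|^3$ present in [11, 20, 22].

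Section 5 shows that the scattering length still governs the exponentially tilted states. We use the quantum de Finetti theorem, as in [17], and complete squares at high momenta in the spirit of [6]. Section 6 deduces the upper bound, and obtains the lower bound from the maximum principle for subharmonic functions. Section 7 treats the dynamics, and Section 8 derives the rate function.

## 2 Main Results

### 2.1 The Limiting Functional and the Rate Function

For the first theorem, the normalized symmetric states $\Psi_N$ are assumed to satisfy
$$
H_N\Psi_N=E_N\Psi_N,\qquad E_N/N\to4\pi\mathfrak a.\tag{H2}
$$
The ground state energy per particle tends to $4\pi\mathfrak a$ [15, Chapters 2 and 5]. Thus (H2) covers the ground state and all eigenfunctions with excitation energy $o(N)$.

Put $\varrho(s)=e^s(1+|s|^{-7/8})$, which is integrable on $(-\infty,0)$. Let $\mathcal X$ be the Banach space of pairs $(z,y)$ with zero spatial mean,
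$$
z\in C((-\infty,0];L^2)\cap C((-\infty,0);H^{7/4}),\qquad y\in C((-\infty,0];H^{7/4}),
$$
and with finite norm
$$
\|(z,y)\|_{\mathcal X}:=\sup_{s<0}\Big\{e^{-s}\big(\|z(s)\|+\|y(s)\|_{H^{7/4}}\big)+\varrho(s)^{-1}\|z(s)\|_{H^{7/4}}\Big\}.\tag{2.1}
$$

**Theorem 2.1.** *Assume (H1)–(H2). There are $c,a_*>0$, depending only on $\mathfrak a$, with the following property. For every self-adjoint $O$ on $L^2(\mathbb T)$ with $\|O\|<c$, the problem (1.6)–(1.8) has exactly one solution with $\|(\eta-1,\psi-\int\psi)\|_{\mathcal X}<a_*$, and*
$$
\lim_{N\to\infty}\frac1N\log\big\langle\Psi_N,e^{\sum_jO_j}\Psi_N\big\rangle=\Lambda(O):=\log\langle\psi(0),e^O\psi(0)\rangle+2\operatorname{Re}\int_{-\infty}^0\ell(s)\,ds.\tag{2.2}
$$
*The functional $\Lambda$ is real analytic. For any bounded self-adjoint $O$, write $O1=m+o_1+io_2$, where $m=\langle1,O1\rangle$ and $o_1,o_2$ are real functions. Then $\Lambda(\lambda O)=\lambda m+\lambda^2\sigma^2/2+\mathcal O(\lambda^3)$, with*
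$$
\sigma^2=\sum_{p\in2\pi\mathbb Z^3\setminus\{0\}}\Big(\frac{|p|^2}{\varepsilon(p)}|\hat o_1(p)|^2+\frac{\varepsilon(p)}{|p|^2}|\hat o_2(p)|^2\Big),\qquad\varepsilon(p)=\sqrt{|p|^4+16\pi\mathfrak a|p|^2}.\tag{2.3}
$$

The second theorem concerns the mean-field dynamics in $\mathbb R^3$,
$$
\Psi_N(t)=e^{-itH_N^{\rm mf}}\varphi^{\otimes N},\qquad H_N^{\rm mf}=\sum_j-\Delta_j+\frac1N\sum_{i<j}v(x_i-x_j),
$$
under the assumption
$$
v\text{ is real and even},\qquad v^2\le C(1-\Delta),\qquad\varphi\in H^2(\mathbb R^3),\qquad\|\varphi\|=1.\tag{H3}
$$
Let $\varphi_s$ solve the Hartree equation $i\partial_s\varphi_s=(-\Delta+v*|\varphi_s|^2)\varphi_s$ with $\varphi_0=\varphi$. The characteristics are now
$$
i\partial_s\psi=(-\Delta+U)\psi,\qquad-i\partial_s\eta=(-\Delta+U)\eta,\qquad U=v*(\eta\psi).\tag{2.4}
$$
We write $\|O\|_\sharp=\|O\|+\|O\|_{H^2\to H^2}$.

**Theorem 2.2.** *Assume (H3) and fix $t>0$. There are $c,a_*,C>0$ with the following property. For every self-adjoint $O$ with $\|O\|_\sharp<c$, the system (2.4) has exactly one solution in $C([0,t];H^2)^2$ such that $\psi(0)=\varphi$, condition (1.8) holds at time $t$, and $\|\psi(t)-\varphi_t\|_{H^2}<a_*$. The functional*
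$$
\Lambda^t(O):=\log\langle\psi(t),e^O\psi(t)\rangle-\operatorname{Im}\int_0^t\!\!\int U\eta\psi\,dx\,ds
$$
*is real analytic, and for all $N\ge2$*
$$
\Big|\log\big\langle\Psi_N(t),e^{\sum_jO_j}\Psi_N(t)\big\rangle-N\Lambda^t(O)\Big|\le C.\tag{2.5}
$$

**Corollary 2.3. [Large Deviations]** *Let $O$ be self-adjoint, with $\|O\|<\infty$ in the setting of Theorem 2.1 and $\|O\|_\sharp<\infty$ in the setting of Theorem 2.2. Let $m$ and $\sigma^2$ be the first two derivatives at $\lambda=0$ of $\Lambda(\lambda O)$, respectively $\Lambda^t(\lambda O)$. If $\sigma^2>0$, there are $x_0>0$ and a function $I$, analytic on $(-x_0,x_0)$, such that for $0<x<x_0$*
$$
\lim_{N\to\infty}\frac1N\log\mathbb P\Big[\frac1N\sum_jO_j-m>x\Big]=-I(x),\qquad I(x)=\frac{x^2}{2\sigma^2}+\mathcal O(x^3).\tag{2.6}
$$
*Under (H1)–(H2), the conjectured bound (1.1) holds for every bounded self-adjoint $O$.*

### 2.2 Future Directions

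**Deviations of arbitrary size.** The interval $(0,x_0)$ is independent of $N$, but it is small, as in the conjecture. For large $O$ several complex characteristics may compete, and we do not prove that the limit exists.

**Gross–Pitaevskii dynamics.** The eigenvalue equation bounds the energy of the tilted state in Section 5. We have no substitute for this bound in real time, which is why Theorem 2.2 is restricted to the mean-field scaling.

## 3 Diagonalization and Perturbation Regime

The first two conditions in (1.7) are solved by the Dyson–Maleev type coordinates
$$
\eta=1+z,\qquad\psi=1+y-\int zy,\qquad\int z=\int y=0.
$$
Since $\int\eta^2\psi=1+\int z(\eta\psi-1)$, the part of $U$ of degree at most one in $(z,y)$ is $b(z+y)$. Set
$$
\mathcal N_z=U\eta-b(z+y),\qquad\mathcal N_y=b(z+y)-U\psi+\int U\psi.
$$
Both functions have mean zero.

**Lemma 3.1.** *In these coordinates, (1.6) is equivalent to*
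$$
\partial_sz=(-\Delta+b)z+by+\mathcal N_z,\qquad\partial_sy=-(-\Delta+b)y-bz+\mathcal N_y.\tag{3.1}
$$

*Proof.* The first equation is the equation for $\eta$. The second says that $\partial_s\psi-\Delta\psi+U\psi$ is a spatial constant $c(s)$. Then $0=\frac d{ds}\int\eta\psi=c(s)\int\eta$, so $c(s)=0$. ∎

The linear part of (3.1) still couples the two time directions. On functions of mean zero, consider the Fourier multipliers
$$
\varepsilon(p)=\sqrt{|p|^4+2b|p|^2},\qquad k(p)=\frac b{|p|^2+b+\varepsilon(p)}=\frac{|p|^2+b-\varepsilon(p)}b.\tag{3.2}
$$
We have $\|k\|<1$, and $k$ maps $L^2$ to $H^2$. The Bogoliubov variables $\alpha=z+ky$, $\beta=y+kz$ therefore define an automorphism of $\mathcal X$, with
$$
z=(1-k^2)^{-1}(\alpha-k\beta),\qquad y=(1-k^2)^{-1}(\beta-k\alpha).
$$
By the two expressions for $k$ in (3.2), the system becomes
$$
\partial_s\alpha=\varepsilon\alpha+\mathcal N_z+k\mathcal N_y,\qquad\partial_s\beta=-\varepsilon\beta+\mathcal N_y+k\mathcal N_z.\tag{3.3}
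$$
Since $\varepsilon(p)\ge|p|^2\ge4\pi^2$, we have for $\tau>0$
$$
\|e^{-\tau\varepsilon}\|\le e^{-3\tau},\qquad\|e^{-\tau\varepsilon}\|_{L^2\to H^{7/4}}\le C\tau^{-7/8}e^{-3\tau}.\tag{3.4}
$$

**Lemma 3.2. [Control of the Nonlinear Terms]** *The maps $\mathcal N_z,\mathcal N_y$ are finite sums of multilinear terms of degree at least two. If $r=\|(z,y)\|_{\mathcal X}\le1$, then*
$$
\|\mathcal N_z(s)\|\le Cr^2\varrho(s),\qquad\|\mathcal N_y(s)\|\le Cr^2e^s.\tag{3.5}
$$
*Each multilinear term obeys the corresponding bound, with $r^2$ replaced by the product of the norms of its arguments.*

*Proof.* Estimate every factor $y$ in $L^\infty$, using $H^{7/4}\subset L^\infty$. Each spatial integral contains at most two factors $z$, which we estimate in $L^2$. Outside the integrals, $\mathcal N_y$ has at most one factor $z$ and $\mathcal N_z$ has at most two. Estimate the first in $L^2$, and the second, if present, in $L^\infty$. ∎

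## 4 The Forward-Backward Fixed Point

**Proposition 4.1. [Global Characteristics]** *There are $\delta_1,r_1,C>0$ such that, for every complex $\zeta\in L^2$ of mean zero with $\delta:=\|\zeta\|<\delta_1$, the problem (1.6)–(1.7) with $\eta(0)=1+\zeta$ has a unique solution with $\|(z,y)\|_{\mathcal X}\le r_1$. It is smooth for $s<0$ and holomorphic in $\zeta$. Moreover,*
$$
\|(z,y)\|_{\mathcal X}\le C\delta,\qquad\|U(s)\|_\infty\le C\delta\varrho(s),\qquad|\eta(s)|\le C\big(1+e^{|s|\Delta}|\zeta|\big).\tag{4.1}
$$
*The action $S$ is holomorphic, $S(0)=0$, and $\psi[\zeta]:=\psi(0)$ satisfies*
$$
\psi[\zeta]=1-k\zeta+\mathcal O(\delta^2),\qquad dS(\zeta)\dot\zeta=\int\psi[\zeta]\,\dot\zeta.\tag{4.2}
$$

*Proof.* **Contraction.** The condition $z(0)=\zeta$ reads $\alpha(0)=(1-k^2)\zeta+k\beta(0)$. Solutions in $\mathcal X$ are thus the fixed points of $(\alpha,\beta)\mapsto(\Gamma^-,\Gamma^+)$, where
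$$
\begin{aligned}
\Gamma^+(s)&=\int_{-\infty}^se^{-(s-\tau)\varepsilon}(\mathcal N_y+k\mathcal N_z)\,d\tau,\\
\Gamma^-(s)&=e^{s\varepsilon}\big[(1-k^2)\zeta+k\Gamma^+(0)\big]-\int_s^0e^{-(\tau-s)\varepsilon}(\mathcal N_z+k\mathcal N_y)\,d\tau.
\end{aligned}
$$
By (3.4), (3.5) and the smoothing property of $k$,
$$
\|\Gamma^+(s)\|_{H^{7/4}}\le Cr^2\int_{-\infty}^se^{-3(s-\tau)}\big[(s-\tau)^{-7/8}e^\tau+\varrho(\tau)\big]d\tau\le Cr^2e^s.
$$
For the backward component we use
$$
\int_s^0e^{-3(\tau-s)}\varrho(\tau)\,d\tau\le Ce^s,\qquad\int_s^0\frac{e^{-3(\tau-s)}}{(\tau-s)^{7/8}}\varrho(\tau)\,d\tau\le Ce^s(1+|s|^{-3/4})\le C\varrho(s).
$$
The map is therefore the sum of a bounded linear function of $\zeta$ and a bounded polynomial on $\mathcal X$ whose terms have degree at least two. For small $\delta$ it is a contraction of a small ball. Its fixed point is holomorphic in $\zeta$ and has norm at most $C\delta$. To first order, $\beta=0$ and $\alpha(0)=(1-k^2)\zeta$. This gives the expansion of $\psi[\zeta]$.

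**Regularity and bounds.** The space $H^r$ is an algebra for $r\ge7/4$. If both components are continuous in $H^r$ on an open time interval, Duhamel's formula for the heat equation makes them continuous in $H^{r+1}$ there. Hence they are smooth for $s<0$.

The bound on $U$ follows from $U=b(\eta\psi-1)-b\int z\eta\psi$. Iterating Duhamel's formula gives, for $s<s'<0$,
$$
|\eta(s)|\le\exp\Big(\int_s^{s'}\|U\|_\infty\Big)\,e^{(s'-s)\Delta}|\eta(s')|.
$$
Letting $s'\to0$ completes (4.1).

**The action.** The quantity $\ell$ is a bounded polynomial in $(z,y)\in L^2\times L^\infty$ that vanishes at zero. So $S$ is well defined and holomorphic. Denote a derivative in $\zeta$ by a dot. Using (1.6) and $\int\eta\psi=1$,
$$
\frac d{ds}\int\psi\dot\eta=\int\eta\psi\,\dot U=\dot\ell.
$$
Integration over $(-\infty,0)$ gives the formula for $dS$. ∎

**Lemma 4.2. [Terminal Condition]** *For small $\|O\|$ there is a unique small $\zeta=\zeta(O)$ such that $(1+\zeta,\psi[\zeta])$ satisfies (1.8). It is real analytic in $O$, and $\zeta(0)=0$.*

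*Proof.* Since $\int\eta=\int\eta\psi=1$, condition (1.8) is equivalent to
$$
1+\zeta-\overline{e^O\psi[\zeta]}\Big/\int\overline{e^O\psi[\zeta]}=0.\tag{4.3}
$$
By (4.2), the derivative in $\zeta$ at $(\zeta,O)=(0,0)$ is the real-linear map $\dot\zeta\mapsto\dot\zeta+k\overline{\dot\zeta}$. It is invertible because $\|k\|<1$. The analytic implicit function theorem applies. ∎

## 5 Control of the Short-Range Correlations

The following proposition contains all the many-body information needed for Theorem 2.1.

**Proposition 5.1.** *Assume (H1)–(H2). Let $M$ be positive and invertible. Suppose it is the sum of the multiplication by a smooth function $w>0$ and a finite-rank operator with smooth kernel. Then, for every bounded self-adjoint $D$,*
$$
\limsup_{N\to\infty}\frac d{d\tau}\Lambda_N(M+\tau D)\Big|_{\tau=0}\le\sup_{\substack{f\in H^1\\\langle f,Mf\rangle=1}}\Big\{\langle f,Df\rangle-2\operatorname{Re}\mathcal E\big(\overline{Mf},f\big)\Big\}.
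$$

Throughout this section we work along a subsequence that realizes the upper limit. Constants may depend on $M$ and on fixed test functions, but not on $N$.

### 5.1 The Tilted State

Write $M=w^{1/2}G^2w^{1/2}$ with $G$ positive. The operators $R^\pm=G^{\pm1}-1$ are self-adjoint, of finite rank, and have smooth kernels. Define
$$
A^\pm=G^{\pm1}\otimes G^{\pm1}-1=R_1^\pm+R_2^\pm+R_1^\pm R_2^\pm,\qquad B=Gw^{1/2}(-\Delta)w^{-1/2}G^{-1}+\Delta.
$$
The operator $B$ is bounded from $H^1$ to $L^2$. Let $\Phi$ be the normalization of $(Gw^{1/2})^{\otimes N}\Psi_N$, and let $\mathcal V_{ij}=N^3V_N(x_i-x_j)$. The eigenvalue equation becomes
$$
\sum_j(-\Delta_j+B_j)\Phi+\frac1N\sum_{i<j}(1+A_{ij}^+)\mathcal V_{ij}(1+A_{ij}^-)\Phi=E_N\Phi.\tag{5.1}
$$

Two-particle operators without subscripts act on particles 1 and 2, and $g_N$ stands for $g_N(x_1-x_2)$. Put $\|X\|_{\mathcal V}=\|\mathcal V^{1/2}X\|$. The Cauchy–Schwarz inequality, applied to the kernel of a one-particle operator $R$, gives
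$$
\|R_jX\|_{\mathcal V}\le\|V\|_{L^1}^{1/2}\|R\|_{L^2\to L^\infty}\|X\|,\qquad j=1,2.\tag{5.2}
$$
In particular $\|A^\pm X\|_{\mathcal V}\le C\|X\|$. With $\Phi^\pm=(1+A^\pm)\Phi$, testing (5.1) against $\Phi$ yields
$$
\frac{E_N}N=\|\nabla_1\Phi\|^2+\langle\Phi,B_1\Phi\rangle+\frac{N-1}{2N}\langle\Phi^+,\mathcal V\Phi^-\rangle.\tag{5.3}
$$
Here $|\langle\Phi,B_1\Phi\rangle|\le C(1+\|\nabla_1\Phi\|)$ and $\operatorname{Re}\langle\Phi^+,\mathcal V\Phi^-\rangle\ge\frac12\|\Phi\|_{\mathcal V}^2-C$. Therefore
$$
\|\nabla_1\Phi\|+\|\Phi\|_{\mathcal V}+\|\Phi^\pm\|_{\mathcal V}\le C.\tag{5.4}
$$

The one-particle density matrices of $\Phi$ are thus relatively compact in trace norm. In this situation the quantum de Finetti theorem [13, Section 2] provides a subsequence and a probability measure $\mu$ on the unit sphere of $L^2(\mathbb T)$ such that, for every $n$, the $n$-particle density matrices converge in trace norm to $\int|u^{\otimes n}\rangle\langle u^{\otimes n}|\,d\mu(u)$.

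Let $P^L$ be the projection onto momenta $|p|\le L$. Applying the convergence to $-\Delta P^L$ shows that $\int\|\nabla u\|^2d\mu<\infty$. Also,
$$
\langle\Phi,B_1\Phi\rangle\to\int\langle u,Bu\rangle\,d\mu.\tag{5.5}
$$
Indeed, replacing $B$ by $P^LB$ costs at most $C/L$ on both sides, and $P^LBP^{L'}\to P^LB$ in norm from $H^1$ to $L^2$ as $L'\to\infty$.

We write $\langle\!\langle\theta,\theta'\rangle\!\rangle=\iint\bar\theta\theta'\,dx\,d\mu(u)$ and $F^\pm(u,x)=(G^{\pm1}u)(x)^2$.

### 5.2 The Pair Correlation at Distance $1/N$

Set $K=N^{3/4}$ and $\Phi^0=(P^K)^{\otimes N}\Phi$. By (5.4), $\|\Phi-\Phi^0\|^2\le CN/K^2\to0$.

Let $\mathcal T$ be the space of two-particle operators with finitely many nonzero entries in the plane wave basis. For $T\in\mathcal T$, the function $\theta_T(u,x)=(Tu^{\otimes2})(x,x)$ is bounded. If every Fourier coefficient of a function $h^{(N)}$ tends to the same number $h$, the convergence of the two-particle density matrices gives
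$$
\big\langle T\Phi^0,h^{(N)}(x_1-x_2)T'\Phi^0\big\rangle\to h\,\langle\!\langle\theta_T,\theta_{T'}\rangle\!\rangle,\qquad T,T'\in\mathcal T.\tag{5.6}
$$

We approximate $A^\pm$ by $T_L^\pm=(P^L)^{\otimes2}A^\pm(P^L)^{\otimes2}$. We have $P^LR^\pm P^L\to R^\pm$ in norm from $L^2$ to $L^\infty$, and $\|(1-P^L)_j\Phi\|\le C/L$. Hence, by (5.2), as $L\to\infty$
$$
\limsup_{N}\|A^\pm\Phi-T_L^\pm\Phi^0\|_{\mathcal V}\to0,\qquad\theta_{T_L^\pm}\to F^\pm-u^2\quad\text{in }L^2(d\mu\,dx).\tag{5.7}
$$
For real $g$ with $|g|\le CV$, it follows from (5.6) and (5.7) that
$$
\langle N^3g_NT\Phi^0,A^-\Phi\rangle\to\Big(\int g\Big)\langle\!\langle\theta_T,F^--u^2\rangle\!\rangle.\tag{5.8}
$$

**Lemma 5.2. [Scattering Profile]** *Let $T\in\mathcal T$. Let $g$ be the sum of a real Schwartz function and a real compactly supported $L^2$ function. Then*
$$
\mathcal C_N(T,g):=\langle N^3g_NT\Phi^0,\Phi\rangle\to\Big(\int g\Big)\langle\!\langle\theta_T,u^2\rangle\!\rangle-\Big(\int g\omega\Big)\langle\!\langle\theta_T,F^-\rangle\!\rangle.\tag{5.9}
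$$

*Proof.* **Continuity in $g$.** We first show that, with $C_T$ independent of $g$,
$$
\limsup_N\Big|\mathcal C_N(T,g)-\Big(\int g\Big)\langle\!\langle\theta_T,u^2\rangle\!\rangle\Big|\le C_T\|g\|_{\dot H^{-1}(\mathbb R^3)}.\tag{5.10}
$$
It suffices to take $T=|e_{p_1}\otimes e_{p_2}\rangle\langle e_{p_3}\otimes e_{p_4}|$, where $e_p=e^{ip\cdot x}$. Since $N^3g_N=\sum_p\hat g(p/N)e_p$,
$$
\mathcal C_N(T,g)=\sum_p\overline{\hat g(p/N)}\,c_N(p),\qquad c_N(p)=\langle\Phi^0,X_1Y_2\Phi\rangle,
$$
with $X=|e_{p_3}\rangle\langle e_{p_1+p}|$ and $Y=|e_{p_4}\rangle\langle e_{p_2-p}|$.

Let $\nu(p)$ be the probability that particle 1 has momentum $p$ in $\Phi$. By (5.4), $\sum|p|^2\nu(p)\le C$. By symmetry,
$$
c_N(p)=\Big\langle\frac1{N-1}\sum_{j\ge2}Y_j^*\Phi^0,X_1\Phi\Big\rangle.
$$
For $i\ne j$ we have $|\langle Y_i^*\Phi^0,Y_j^*\Phi^0\rangle|=|\langle Y_j\Phi^0,Y_i\Phi^0\rangle|\le\nu(p_2-p)$. Consequently
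$$
|c_N(p)|\le\nu(p_1+p)^{1/2}\Big(\nu(p_2-p)+\frac1{N-1}\Big)^{1/2}.
$$
For $L>2(|p_1|+|p_2|)$, the momenta $|p|>L$ therefore contribute at most
$$
C\|g\|_{L^1}L^{-2}+C\Big(\frac1N\sum_{p\ne0}\frac{|\hat g(p/N)|^2}{|p|^2}\Big)^{1/2}.
$$
The expression in brackets is a Riemann sum, and it converges to $\|g\|_{\dot H^{-1}}^2$. Small values of $|p|/N$ are controlled because $\hat g$ is bounded, and large values because $N^{-3}\sum|\hat g(p/N)|^2=N^3\|g_N\|^2$ is bounded.

The sum over $|p|\le L$ converges to
$$
\Big(\int g\Big)\int\overline{\hat u(p_3)\hat u(p_4)}\sum_{|p|\le L}\hat u(p_1+p)\hat u(p_2-p)\,d\mu.
$$
As $L\to\infty$ this tends to $(\int g)\langle\!\langle\theta_T,u^2\rangle\!\rangle$, which proves (5.10).

**The scattering equation.** Let $\chi$ be real with $\hat\chi\in C_c^\infty(\mathbb R^3\setminus\{0\})$. We test (5.1) against
$$
\Theta=N\chi_NT\Phi^0.
$$
Since $\|\chi_N\|\le CN^{-3/2}$, we have $\|\Theta\|+\|\nabla_3\Theta\|\le CN^{-1/2}$.

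For large $N$, particles 1 and 2 have momenta larger than $K$ in $\Theta$, and all others have momenta at most $K$. For an index set $J\supset\{1,2\}$ with $|J|\ge N-2$, let $\Pi_J$ be the projection that imposes these conditions on the particles in $J$. Its $\binom{|J|}2$ images under permutations of $J$ are mutually orthogonal. Hence
$$
|\langle\Theta',X\rangle|\le\frac CN\|\Theta'\|\|X\|\qquad\text{if }\Theta'=\Pi_J\Theta'\text{ and }X\text{ is symmetric in }(x_j)_{j\in J}.\tag{5.11}
$$
Moreover $\|P^K(1-\Delta)^{-1/2}\|_{L^2\to L^\infty}\le CK^{1/2}$, so (5.2) gives
$$
\|\mathcal V_{ij}^{1/2}(1+A_{ij}^+)\Theta\|\le CK^{1/2}N^{-1/2}=CN^{-1/8}\qquad\text{if }i<j,\ j\ge3.\tag{5.12}
$$
We now go through the terms of (5.1), using (5.4) each time.

- The term $E_N\langle\Theta,\Phi\rangle$ is $\mathcal O(N^{-1/2})$ by (5.11).
- For $j\ge3$, the quantity $\langle\nabla_j\Theta,\nabla_j\Phi\rangle+\langle\Theta,B_j\Phi\rangle$ is $\mathcal O(N^{-3/2})$, by (5.11) with $J$ the complement of $\{j\}$. The sum over $j$ is $\mathcal O(N^{-1/2})$.
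- The terms with $B_1$ and $B_2$ are $\mathcal O(\|\Theta\|)$.
- The $2(N-2)$ interactions with $i\le2<j$ carry the factor $1/N$. By (5.12) they sum to $\mathcal O(N^{-1/8})$.
- The interactions with $3\le i<j$ gain a second factor $1/N$ from (5.11), with $J$ the complement of $\{i,j\}$. By (5.12) they also sum to $\mathcal O(N^{-1/8})$.
- The function $(-\Delta_1-\Delta_2)\Theta$ equals $N^3(-2\Delta\chi)_NT\Phi^0$ plus a remainder of norm $\mathcal O(N^{1/2})$ in the range of $\Pi_{\{1,\dots,N\}}$. By (5.11) it contributes $\mathcal C_N(T,-2\Delta\chi)+o(1)$.
- We have $\|A^+\Theta\|_{\mathcal V}\le C\|\Theta\|$, and $\chi_N(x)=\chi(Nx)+o(1)$ uniformly on the support of $V_N$. So the interaction between 1 and 2 contributes $\langle N^3(V\chi)_NT\Phi^0,\Phi^-\rangle+o(1)$.

Put $g_\chi=(-2\Delta+V)\chi$. Together with (5.8), these estimates give
$$
\mathcal C_N(T,g_\chi)\to\Big(\int V\chi\Big)\langle\!\langle\theta_T,u^2-F^-\rangle\!\rangle.
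$$
By (1.3), $\int g_\chi=\int V\chi=\int g_\chi\omega$. So (5.9) holds for $g_\chi$.

**Density.** The operator $-2\Delta+V$ is an isomorphism from $\dot H^1$ to $\dot H^{-1}$, and the admissible $\chi$ are dense in the real space $\dot H^1$. We may therefore make $\|g-g_\chi\|_{\dot H^{-1}}$ arbitrarily small. Apply (5.10) to $g-g_\chi$, and use $|\int(g-g_\chi)\omega|\le\|\nabla\omega\|\|g-g_\chi\|_{\dot H^{-1}}$. ∎

### 5.3 The Limiting Energy Inequality

*Proof of Proposition 5.1.* We shall use the identity
$$
\sup_{T\in\mathcal T}\big\{2\operatorname{Re}\langle\!\langle\theta_T,F^-\rangle\!\rangle-\langle\!\langle\theta_T,\theta_T\rangle\!\rangle\big\}=\langle\!\langle F^-,F^-\rangle\!\rangle\in[0,\infty].\tag{5.13}
$$
To approach the supremum, take $T=\mathbf 1_{\{|p_1+p_2|\le L'\}}(P^LG^{-1}P^L)^{\otimes2}$. Then $\theta_T=P^{L'}[(P^LG^{-1}P^Lu)^2]$. Let $L\to\infty$ by dominated convergence, and then $L'\to\infty$ by monotone convergence.

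**Kinetic energy.** With $\chi$ as in the proof of Lemma 5.2, set
$$
\Xi=-\sum_{j\ge2}\chi_N(x_1-x_j)T_{1j}\Phi^0.
$$
In the $j$-th summand, exactly the particles 1 and $j$ have momenta above $K$. The summands of $\nabla_1\Xi$ are thus orthogonal, and (5.6) gives
$$
\|\nabla_1\Xi\|^2\to\|\nabla\chi\|^2\langle\!\langle\theta_T,\theta_T\rangle\!\rangle.
$$
By symmetry, (5.11) and Lemma 5.2,
$$
\langle\nabla_1\Xi,\nabla_1\Phi\rangle=\mathcal C_N(T,\Delta\chi)+o(1)\to\Big(\int\nabla\chi\cdot\nabla\omega\Big)\langle\!\langle\theta_T,F^-\rangle\!\rangle.
$$
For fixed $L$ and large $N$ we have $P_1^L\Xi=0$, so
$$
\|\nabla_1\Phi\|^2\ge\|\nabla_1P_1^L\Phi\|^2+2\operatorname{Re}\langle\nabla_1\Xi,\nabla_1\Phi\rangle-\|\nabla_1\Xi\|^2.
$$
Let $N\to\infty$, then $L\to\infty$ and $\chi\to\omega$ in $\dot H^1$. By (5.13),
$$
\liminf_N\|\nabla_1\Phi\|^2\ge\int\|\nabla u\|^2d\mu+\|\nabla\omega\|^2\langle\!\langle F^-,F^-\rangle\!\rangle.\tag{5.14}
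$$
Since $\omega\ne0$, this shows that $F^-\in L^2(d\mu\,dx)$. The same holds for $F^+$ by (5.7).

**Potential energy.** For real $g$ with $|g|\le CV$, adding (5.8) and (5.9) gives
$$
\langle N^3g_NT\Phi^0,\Phi^-\rangle\to\Big(\int g(1-\omega)\Big)\langle\!\langle\theta_T,F^-\rangle\!\rangle.\tag{5.15}
$$
Expand $\|\Phi^--(1-\omega(N(x_1-x_2)))T\Phi^0\|_{\mathcal V}^2\ge0$, and use (5.6), (5.15) and (5.13). This yields
$$
\liminf_N\|\Phi^-\|_{\mathcal V}^2\ge\Big(\int V(1-\omega)^2\Big)\langle\!\langle F^-,F^-\rangle\!\rangle.
$$
Next, (5.7) and (5.15) with $g=V$ give
$$
\langle\Phi^+-\Phi^-,\mathcal V\Phi^-\rangle\to b\,\langle\!\langle F^+-F^-,F^-\rangle\!\rangle.
$$

**Conclusion.** By (1.3), $\|\nabla\omega\|^2+\frac12\int V(1-\omega)^2=b/2$. Insert (5.5), (5.14) and the last two displays into the real part of (5.3). The multiples of $\langle\!\langle F^-,F^-\rangle\!\rangle$ cancel, and (H2) gives
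$$
\int\big(\|\nabla u\|^2+\operatorname{Re}\langle u,Bu\rangle\big)d\mu+\frac b2\operatorname{Re}\langle\!\langle F^+,F^-\rangle\!\rangle\le\frac b2.
$$
Put $f=w^{-1/2}G^{-1}u$. Then $Mf=w^{1/2}Gu$ and $\langle f,Mf\rangle=1$, and the inequality reads
$$
\int\operatorname{Re}\mathcal E\big(\overline{Mf},f\big)\,d\mu\le0.
$$
Finally,
$$
\frac d{d\tau}\Lambda_N(M+\tau D)\Big|_{\tau=0}=\big\langle\Phi,(G^{-1}w^{-1/2}Dw^{-1/2}G^{-1})_1\Phi\big\rangle\to\int\langle f,Df\rangle\,d\mu.
$$
These two relations prove the proposition. ∎

## 6 Justification of the Limiting Functional

For $\eta,\psi\in L^2$ with $\int\eta\psi=1$, and a positive weight $w$ bounded above and away from zero, define a positive invertible operator $M[\eta,\psi,w]$ by
$$
\langle f,M[\eta,\psi,w]f\rangle=|c|^2+\int w|q|^2,\qquad c=\int\eta f,\qquad q=f-c\psi.\tag{6.1}
$$
Note that $\int\eta q=0$.

**Lemma 6.1. [Comparison]** *Suppose (1.8) holds, and put $c_*=\langle\psi,e^O\psi\rangle$. If $\|O\|+|\log c_*|\le\kappa$, then*
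$$
c_*M[\eta,\psi,e^{-\kappa}]\le e^O\le c_*M[\eta,\psi,e^\kappa].
$$

*Proof.* We have $\langle e^O\psi,q\rangle=c_*\int\eta q=0$. Thus $\langle f,e^Of\rangle=c_*|c|^2+\langle q,e^Oq\rangle$, and $c_*e^{-\kappa}\le e^O\le c_*e^\kappa$. ∎

### 6.1 The Upper Bound

**Lemma 6.2.** *Let $(\eta,\psi)$ be a smooth solution of (1.6) with $\int\eta\psi=1$. Let $w\ge1$ be smooth with $\partial_sw+\Delta w=\gamma(s)w$, and put $M_s=M[\eta,\psi,w]$. For $f\in H^1$ with $\langle f,M_sf\rangle=1$, set $n=\int w|q|^2$ and $d=\eta-w\bar\psi$. Then*
$$
\mathcal D:=\langle f,M_s'f\rangle-2\operatorname{Re}\mathcal E\big(\overline{M_sf},f\big)-2\operatorname{Re}\ell
$$
*satisfies*
$$
\mathcal D\le(\gamma+2\|U\|_\infty)n-2\|\nabla q\|^2+C\Big[\|dq\|^2+n\|\operatorname{Im}(\eta\psi)\|^2+n\|d\|^2\big(\|\eta\psi\|^2+\|\eta q\|^2\big)\Big].
$$

*Proof.* After multiplying $f$ by a phase we have $c\ge0$ and $c^2+n=1$. By (6.1),
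$$
g:=\overline{M_sf}=(c-c_1)\eta+w\bar q,\qquad c_1:=\int w\psi\bar q.
$$
Let $h=-\Delta+U$, understood as a bilinear form on $H^1$, and let $Z=gf-\eta\psi$. Expanding the square and using $\int gf=1$ gives
$$
\mathcal E(g,f)=\int g\,hf+\frac b2\int Z^2-\ell.
$$
With $f$ fixed, (1.6) gives $\partial_sc=\int\eta\,hf$ and $\partial_sq=c\,h\psi-\psi\int\eta\,hf$. Hence
$$
\langle f,M_s'f\rangle-2\operatorname{Re}\int g\,hf=\int\partial_sw\,|q|^2-2\operatorname{Re}\int w\bar q\,hq.
$$
After an integration by parts we obtain the identity
$$
\mathcal D=\int(\gamma-2\operatorname{Re}U)w|q|^2-2\int w|\nabla q|^2-b\operatorname{Re}\int Z^2.
$$
Now $-\operatorname{Re}Z^2\le(\operatorname{Im}Z)^2$, and
$$
Z=-n\,\eta\psi-c_1(c\,\eta\psi+\eta q)+c(\eta q+w\psi\bar q)+w|q|^2.
$$
The last term is real, and $\operatorname{Im}(\eta q+w\psi\bar q)=\operatorname{Im}(dq)$. Since $\int\eta q=0$, we also have $\bar c_1=-\int d\,q$, so $|c_1|^2\le n\|d\|^2$. The estimate follows. ∎

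For a general bounded observable, $\zeta$ is only square integrable, so $\eta$ may be unbounded as $s\to0$. To handle this we choose a weight $w$ that dominates $|\eta|$ pointwise.

**Proposition 6.3.** *There are $\kappa_0,\delta_0>0$, depending only on $b$, such that the operators $M_\zeta^\pm:=M[1+\zeta,\psi[\zeta],e^{\pm\kappa_0}]$ satisfy*
$$
\limsup_N\Lambda_N(M_\zeta^+)\le2\operatorname{Re}S(\zeta)\qquad\text{for }\|\zeta\|<\delta_0.
$$

*Proof.* **Choice of the weight.** Let $\delta=\|\zeta\|\le\kappa_0\le1/4$ with $\delta<\delta_1$, and take the solution of Proposition 4.1. For a smooth function $\kappa(s)$ with values in $[0,3\kappa_0]$, put
$$
\xi=e^{|s|\Delta}|\zeta|,\qquad w=e^{\kappa(s)}(1+\xi).
$$
Then $\gamma=\kappa'$, $\|\xi\|\le\delta$ and $\|\xi\|_\infty\le C\delta(1+\varrho)$. By (4.1),
$$
|\eta|+|d|\le Cw,\qquad|d|\le|z|+C(\kappa_0+\xi).
$$
In particular $\|d\|\le C\kappa_0$ and $\|d\|_\infty\le C(\kappa_0+\delta\varrho)$. It follows that
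$$
\|dq\|^2\le C(\kappa_0+\delta\varrho)n,\qquad\|\eta q\|^2\le C\|\eta\|_\infty n\le C(1+\delta\varrho),\qquad\|\eta\psi-1\|\le C\delta.
$$
The bracket in Lemma 6.2 is therefore at most $C(\kappa_0+\delta\varrho)n$.

Since $\|q\|^2\le n\le C(1+\delta\varrho)\|q\|^2$, we have $\kappa_0n\le C\kappa_0\|q\|^2+C\delta\varrho n$. Also $|\int q|=|\int zq|\le\frac12\|q\|$ for small $\delta$, so Poincaré's inequality gives $\|\nabla q\|^2\ge3\pi^2\|q\|^2$. The constants so far depend only on $b$. Fixing $\kappa_0$ small enough, we arrive at
$$
\mathcal D\le(\kappa'+C_0\delta\varrho)n-10\|q\|^2.\tag{6.2}
$$

Suppose that $\mathcal D\le0$ for all admissible $f$ and all $s\in[s_0,s_1]\subset(-\infty,0)$. The derivatives $\frac d{ds}\Lambda_N(M_s)$ are bounded there uniformly in $N$. Proposition 5.1 with $D=M_s'$ and Fatou's lemma then give
$$
\limsup_N\big[\Lambda_N(M_{s_1})-\Lambda_N(M_{s_0})\big]\le2\operatorname{Re}\int_{s_0}^{s_1}\ell.\tag{6.3}
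$$

**The constant solution.** Take $\zeta=0$, and let $\kappa$ increase linearly from $0$ to $3\kappa_0$ on an interval of length one. Here $\ell=0$, and $\mathcal D\le(3\kappa_0e^{3\kappa_0}-10)\|q\|^2\le0$. Since $M[1,1,1]$ is the identity,
$$
\limsup_N\Lambda_N(M[1,1,e^{3\kappa_0}])\le0.\tag{6.4}
$$

**The general solution.** Take $\kappa(s)=\kappa_0+C_0\delta\int_s^0\varrho$, which is at most $2\kappa_0$ if $\delta_0$ is small. By (6.2), $\mathcal D\le0$.

As $s_0\to-\infty$, the operator $M_{s_0}$ converges in norm to $M[1,1,w_\infty]$ with a constant $w_\infty\le e^{3\kappa_0}$. At the other end, $M_{s_1}\ge M[\eta(s_1),\psi(s_1),e^{\kappa_0}]$, and the latter converges in norm to $M_\zeta^+$ as $s_1\to0$. The claim follows from (6.3), (6.4), and the monotonicity and equicontinuity of $\Lambda_N$. ∎

### 6.2 The Lower Bound

**Proposition 6.4.** *For $\|\zeta\|<\delta_0$, we have $\Lambda_N(M_\zeta^-)\to2\operatorname{Re}S(\zeta)$.*

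*Proof.* For complex $\tau$ with $|\tau|\|\zeta\|<\delta_0$, define $\mathcal A_\tau:L^2\to\mathbb C\oplus L^2$ by $\mathcal A_\tau f=(c,e^{-\kappa_0/2}q)$. Here $c$ and $q$ are given by (6.1) for the pair $(1+\tau\zeta,\psi[\tau\zeta])$. The operator $\mathcal A_\tau$ is holomorphic in $\tau$, and $\mathcal A_\tau^*\mathcal A_\tau=M_{\tau\zeta}^-$. Therefore
$$
\phi_N(\tau):=\Lambda_N(M_{\tau\zeta}^-)-2\operatorname{Re}S(\tau\zeta)=\frac2N\log\|\mathcal A_\tau^{\otimes N}\Psi_N\|-2\operatorname{Re}S(\tau\zeta)
$$
is subharmonic.

The functions $\phi_N$ are locally bounded and equicontinuous. Let $\phi$ be any locally uniform limit of a subsequence. It is subharmonic, and $\phi\le0$ by Proposition 6.3, because $M^-_{\tau\zeta}\le M^+_{\tau\zeta}$.

Since $M_0^-=(M_0^+)^{-1}$, the Cauchy–Schwarz inequality gives $\Lambda_N(M_0^-)\ge-\Lambda_N(M_0^+)$. Hence $\phi(0)\ge0$, again by Proposition 6.3. The maximum principle forces $\phi\equiv0$. Thus $\phi_N(1)\to0$. ∎

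### 6.3 Proof of Theorem 2.1

Existence and uniqueness of the solution, and analyticity of $\Lambda$, follow from Proposition 4.1 and Lemma 4.2. For small $\|O\|$ and $\zeta=\zeta(O)$, Lemma 6.1 gives
$$
\log c_*+\Lambda_N(M_\zeta^-)\le\Lambda_N(e^O)\le\log c_*+\Lambda_N(M_\zeta^+).
$$
Propositions 6.3 and 6.4 now yield (2.2).

To obtain the expansion, replace $O$ by $\lambda O$ and denote $\partial_\lambda$ by a dot. All functions are taken at $s=0$. By (1.8),
$$
\Lambda(\lambda O)=2\operatorname{Re}S(\zeta)-\log\langle\bar\eta,e^{-\lambda O}\bar\eta\rangle.
$$
On differentiating, the two terms containing $\dot\zeta$ cancel by (4.2). What remains is
$$
\frac d{d\lambda}\Lambda(\lambda O)=\frac{\langle\psi,Oe^{\lambda O}\psi\rangle}{\langle\psi,e^{\lambda O}\psi\rangle}.
$$
At $\lambda=0$ this equals $m$, and its derivative is $\|o\|^2-2\operatorname{Re}\langle o,k\dot\zeta\rangle$, where $o=o_1+io_2$. Equation (4.3) gives $\dot\zeta+k\overline{\dot\zeta}=\bar o$, so
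$$
\dot\zeta=(1+k)^{-1}o_1-i(1-k)^{-1}o_2.
$$
Consequently
$$
\sigma^2=\Big\langle o_1,\frac{1-k}{1+k}o_1\Big\rangle+\Big\langle o_2,\frac{1+k}{1-k}o_2\Big\rangle.
$$
This is (2.3), because $(1-k)/(1+k)=|p|^2/\varepsilon$. ∎

## 7 The Mean-Field Dynamics

In real time the operators (6.1) give both bounds directly. We need one estimate from Pickl's counting method [18].

**Lemma 7.1.** *Let $P$ be an orthogonal projection on a Hilbert space, and $Q=1-P$. Let $Y$ be a bounded self-adjoint two-particle operator with $P_1YP_1=P_2YP_2=0$. If $\Phi$ is a normalized symmetric $N$-particle vector and $n=\|Q_1\Phi\|^2$, then*
$$
|\langle\Phi,Y_{12}\Phi\rangle|\le C\|Y\|(n+N^{-1}).
$$

*Proof.* We have $\|(1-P_1P_2)\Phi\|^2\le2n$ and $YP_1P_2=Q_1Q_2YP_1P_2$. It therefore suffices to estimate
$$
\langle\Phi,Q_1Q_2Y_{12}P_1P_2\Phi\rangle=\Big\langle Q_1\Phi,\frac1{N-1}\sum_{j\ge2}X_j\Big\rangle,\qquad X_j=Q_jY_{1j}P_1P_j\Phi.
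$$
Here $\|X_j\|\le\|Y\|$, and $|\langle X_i,X_j\rangle|=|\langle Q_jX_i,Q_iX_j\rangle|\le\|Y\|^2n$ for $i\ne j$. The Cauchy–Schwarz inequality concludes. ∎

*Proof of Theorem 2.2.* Constants may depend on $t$, $\varphi$ and $v$. Put $\delta=\|O\|_\sharp$.

**The characteristics.** By (H3), $\|v*(fg)\|_\infty\le C\|f\|_{H^1}\|g\|$. The Leibniz rule shows that $(f,g,h)\mapsto(v*(fg))h$ is a bounded trilinear map on $H^2$, and that
$$
\|(v*|f|^2)f\|_{H^2}\le C\|f\|_{H^1}^2\|f\|_{H^2}.
$$
With conservation of mass and energy, this makes the Hartree flow $\mathsf H_s$ global in $H^2$. The flow of (2.4) on $[0,t]$ is defined and analytic for data near the trajectory $(\psi,\eta)=(\varphi_s,\bar\varphi_s)$. It conserves $\int\eta\psi$.

Given $f$ near $\varphi_t$, set $\psi(t)=f$, define $\eta(t)$ by (1.8), and solve (2.4) backwards. The resulting $\psi(0)$ is real analytic in $(f,O)$. At $O=0$ it equals $\|f\|\,\mathsf H_{-t}(f/\|f\|)$. This map is a local diffeomorphism, since replacing $-t$ by $t$ gives its inverse.

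The implicit function theorem yields a locally unique $f$, analytic in $O$, for which $\psi(0)=\varphi$. Furthermore,
$$
\sup_{0\le s\le t}\big(\|\psi(s)-\varphi_s\|_{H^2}+\|\eta(s)-\bar\varphi_s\|_{H^2}\big)\le C\delta.\tag{7.1}
$$

**A differential inequality.** Let $M_s=M[\eta,\psi,e^{\kappa(s)}]$, where $\kappa$ is smooth and $|\kappa|\le1$. For the scalar product $\langle\cdot,M_s\cdot\rangle$, the map $Pf=\psi\int\eta f$ is an orthogonal projection. With $Q=1-P$, put
$$
Z(s)=\langle\Psi_N(s),M_s^{\otimes N}\Psi_N(s)\rangle,\qquad n(s)=Z(s)^{-1}\langle\Psi_N(s),M_s^{\otimes N}Q_1\Psi_N(s)\rangle\in[0,1].
$$
Let $h=-\Delta+U$, $\Omega=\int U\eta\psi$ and $W=v(x_1-x_2)-U(x_1)-U(x_2)+\Omega$. Then $P_1WP_1=P_2WP_2=0$, and
$$
H_N^{\rm mf}=\sum_jh_j+\frac1N\sum_{i<j}W_{ij}-\frac1N\sum_jU(x_j)-\frac{N-1}2\Omega.
$$

If $i\partial_sf=hf$, then $\int\eta f$ is constant and $i\partial_sq=hq$. Hence
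$$
M_s'-iM_sh+ih^*M_s=e^\kappa Q^*(\kappa'+2\operatorname{Im}U)Q.
$$
By (7.1), $\|\operatorname{Im}U\|_\infty\le C\delta$. So $M_s'$ and the terms $h_j$ together contribute $Nn(\kappa'+\mathcal O(\delta))$ to $(\log Z)'$.

Again by (7.1), the self-adjoint operator $R=M_s-e^\kappa$ has norm at most $C(\delta+|\kappa|)$ from $L^2$ to $H^1$. By (H3), the operators $v(x_1-x_2)R_j$, $j=1,2$, and their adjoints obey the same bound on $L^2$. Since $\|\operatorname{Im}W\|_\infty\le C\delta$, the operator
$$
Y=-i\big(W-(M_s^{\otimes2})^{-1}\overline WM_s^{\otimes2}\big)
$$
has norm at most $C(\delta+|\kappa|)$. It is twice the imaginary part of $W$ for the new scalar product, so Lemma 7.1 applies to it. The last two terms of $H_N^{\rm mf}$ contribute $-N\operatorname{Im}\Omega+\mathcal O(1)$. Altogether,
$$
\big|(\log Z)'+N\operatorname{Im}\Omega-N\kappa'n\big|\le C_1(\delta+|\kappa|)Nn+C_1.\tag{7.2}
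$$

**Conclusion.** Choose $A\ge\max(1,2C_1)$, independent of $O$, so that $\|O\|+|\log c_*|\le A\delta$ for $c_*=\langle\psi(t),e^O\psi(t)\rangle$. Use the two functions
$$
\kappa_\pm(s)=\pm A\delta e^{A(t-s)}.
$$
For small $\delta$ they are bounded by 1 in absolute value, and $\mp\kappa_\pm'\ge C_1(\delta+|\kappa_\pm|)$. Since $\psi(0)=\varphi$, the corresponding functions $Z_\pm$ satisfy $Z_\pm(0)=1$. Thus (7.2) gives
$$
\log Z_+(t)\le-N\int_0^t\operatorname{Im}\Omega+C_1t,\qquad\log Z_-(t)\ge-N\int_0^t\operatorname{Im}\Omega-C_1t.
$$
Lemma 6.1 at time $t$, whose proof is unchanged on $\mathbb R^3$, now yields (2.5). ∎

## 8 The Rate Function

*Proof of Corollary 2.3.* This is the local form of the Gärtner–Ellis argument [8, Section 2.3]. Let $X_N=N^{-1}\sum_jO_j-m$. By Theorem 2.1 or 2.2, the quantity $N^{-1}\log\mathbb Ee^{\lambda NX_N}$ converges for small $|\lambda|$ to an analytic function $\mathcal L(\lambda)=\sigma^2\lambda^2/2+\mathcal O(\lambda^3)$.

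If $\sigma^2>0$, then $\mathcal L'$ has an increasing analytic inverse $\lambda(x)$ near zero. Put $I(x)=x\lambda(x)-\mathcal L(\lambda(x))$. This function has the expansion in (2.6), and Chebyshev's inequality gives the upper bound.

For the lower bound we use Cramér's change of measure [7]. Take $x'$ slightly larger than $x$, and tilt the law of $X_N$ by $e^{\lambda(x')NX_N}$. Since $\mathcal L$ is differentiable at $\lambda(x')$, Chebyshev's inequality shows that $X_N\to x'$ in probability under the tilted law. For $0<r<x'-x$, it follows that
$$
\liminf_N\frac1N\log\mathbb P[X_N>x]\ge\liminf_N\frac1N\log\mathbb P\big[|X_N-x'|<r\big]\ge-I(x')-r\lambda(x').
$$
Letting $r\to0$ and $x'\downarrow x$ proves (2.6). In the setting of Theorem 2.1 this gives (1.1) with $\sigma_0=\sigma$.

It remains to prove (1.1) when $\sigma=0$. By (2.3), this means $O1=m1$. Then $\zeta(\lambda O)=0$, and $\mathcal L$ vanishes on an interval $[0,\lambda_0]$ with $\lambda_0>0$. Chebyshev's inequality bounds the left side of (1.1) by $-\lambda_0x$. For small $x$, this implies (1.1) with any $\sigma_0>0$. ∎
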